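\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb}
\usepackage[T1]{fontenc}

\theoremstyle{plain}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem{thm}{Theorem}[subsection]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\htop}{h_{\mathrm{top}}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\pr}{\operatorname{pr}}
\newcommand{\F}{\mathcal{F}}

\begin{document}

\title{Topological entropy through Lagrangian barcodes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
This paper shows that the topological entropy of a smooth symplectomorphism of a Liouville domain or of a closed monotone manifold is, in every dimension, the exponential growth rate of the total persistence of Lagrangian Floer barcodes. No hyperbolicity is assumed. As an application, Ma\~n\'e's formula, which computes the entropy of a geodesic flow by counting geodesic arcs, is extended to all Reeb flows on cosphere bundles and to all compactly supported Hamiltonian diffeomorphisms of cotangent bundles. We also show that the accuracy with which bars are counted has to improve with time. From dimension six on, barcode entropy at fixed accuracy can be an arbitrarily small fraction of the topological entropy, for all pairs of Lagrangians at once.
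\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Overview of results}
Let $\phi$ be a $C^\infty$ symplectomorphism of $(M^{2n},\omega)$. It acts on Lagrangian submanifolds by isometries of the Hofer and spectral metrics. To see the dynamics of $\phi$ in these metric spaces, one looks at the growth of the complexity of $\phi^m(L)$. Ambrosioni, Biran and Cornea \cite{ABC} measure this complexity by the number of cones needed to approximate $\phi^m(L)$ with a given accuracy. They obtain a weighted version of the categorical entropy of \cite{DHKK}, and they tie it to the barcode entropy of \c{C}ineli, Ginzburg and G\"urel \cite{CGG1}.

The basic question about these invariants is whether they recover the topological entropy $\htop(\phi)$. For barcodes this is known on surfaces and, more generally, when the entropy is carried by hyperbolic sets. We show here that the answer is positive in all dimensions if the accuracy is allowed to improve subexponentially with $m$, and that it is negative at fixed accuracy.

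We work in either of the following settings, with all manifolds connected.
\begin{itemize}
\item[(E)] $M$ is a Liouville domain, the Lagrangians are closed and exact, and $\phi$ is exact with support in the interior.
\item[(M)] $M$ is closed and monotone, and $\phi$ is arbitrary. The Lagrangians are closed and monotone, of minimal Maslov number at least $2$, with the same monotonicity constant and the same mod $2$ count of Maslov $2$ disks.
\end{itemize}
Let $\beta_1\geq\beta_2\geq\dots\geq 0$ be the lengths, possibly infinite, of the bars in the Floer barcode of a pair $(L,L')$, see \S\ref{sec:setting}. Let $b_\epsilon(L,L')$ be the number of those larger than $\epsilon$. The \emph{relative barcode entropy} \cite{CGG1} and its \emph{sequential} version \cite{CGG2} are
\begin{align*}
\hbar(\phi;L,L')&=\lim_{\epsilon\to0}\ \limsup_{m\to\infty}\frac1m\log^+ b_\epsilon(\phi^mL,L'),\\
\hat\hbar(\phi;L,L')&=\sup_{(\epsilon_m)}\ \limsup_{m\to\infty}\frac1m\log^+ b_{\epsilon_m}(\phi^mL,L').
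\end{align*}
The supremum is over sequences in $(0,1]$ with $\frac1m\log\epsilon_m\to0$. It is shown in these papers that $\hbar\leq\hat\hbar\leq\htop$. We will also use the \emph{total persistence} of degree $q$, a standard notion in persistence theory \cite{CEHM}:
$$\Pi_q(L,L')=\sum_i\min(\beta_i,1)^q .$$

\begin{dfn}
A \emph{test family} is a family $L_s=g_s(L_0)$, $s\in S$, where $S$ is a finite disjoint union of closed Euclidean balls and the $g_s$ are the time-one maps of a smooth family of Hamiltonians. A point $a=(s,x)\in \mathrm{Int}(S)\times L_0$ is \emph{regular} if the map $(s,x)\mapsto T_{g_s(x)}L_s$, with values in the Lagrangian Grassmannian bundle of $M$, is a submersion at $a$. We put $e(a)=g_s(x)$. The family \emph{covers} a set $X\subset M$ if each point of $X$ is $e(a)$ for some regular $a$.
\end{dfn}

Every Hamiltonian isotopy class contains a test family covering any given compact subset of the interior of $M$ (\S\ref{sec:setting}). Our main result says that two such families compute the entropy of all maps supported in that subset.

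\begin{mainthm}\label{thm:A}
In the setting \textnormal{(E)} or \textnormal{(M)}, let $\{L_s\}_{s\in S}$ and $\{L'_{s'}\}_{s'\in S'}$ be test families covering the support of $\phi$, and let $q>n/2$.
\begin{itemize}
\item[i.] We have
$$\htop(\phi)=\lim_{m\to\infty}\frac1m\log^+\int_{S\times S'}\Pi_q(\phi^mL_s,L'_{s'})\,ds\,ds' .$$
\item[ii.] There is a single pair $L=L_s$, $L'=L'_{s'}$ such that
$$\htop(\phi)=\limsup_{m\to\infty}\frac1m\log^+\Pi_q(\phi^mL,L')=\hat\hbar(\phi;L,L') .$$
\end{itemize}
\end{mainthm}

A closed monotone $M$ need not be known to contain monotone Lagrangians. One can always apply the theorem to $\mathrm{id}\times\phi$ and to the class of the diagonal in $(M\times M,-\omega\oplus\omega)$.

Theorem \ref{thm:A} has a consequence whose statement involves no Floer theory. Let $N^n$ be a closed Riemannian manifold and let $F_x$ be the fiber of $T^*N$ over $x$. Ma\~n\'e \cite{Ma} proved that the entropy of the geodesic flow is the growth rate of the average number of geodesic arcs between two points. His proof, like the extension to optical Hamiltonians in \cite{Ni}, rests on the twist property of the vertical distribution. It turns out that no such property is needed.

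\begin{mainthm}\label{thm:B}
\begin{itemize}
\item[i.] For every compactly supported Hamiltonian diffeomorphism $\phi$ of $T^*N$,
$$\htop(\phi)=\lim_{m\to\infty}\frac1m\log^+\int_{N\times N}\#\big(\phi^m(F_x)\cap F_y\big)\,dx\,dy .$$
\item[ii.] Let $\rho^t$ be the Reeb flow of any smooth contact form for the standard cooriented contact structure on $S^*N$. Let $n_T(x,y)$ be the number of Reeb chords of length at most $T$ from $S^*_xN$ to $S^*_yN$. Then
$$\htop(\rho^1)=\lim_{T\to\infty}\frac1T\log^+\int_{N\times N}n_T(x,y)\,dx\,dy .$$
\end{itemize}
\end{mainthm}

The inequality $\geq$ in these formulas comes from Yomdin's theorem, and it underlies the lower bounds for entropy in \cite{FS,MS}. The new part is the opposite inequality. It holds even if $\phi$ maps fibers to fibers near an invariant set of maximal entropy.

Our last result shows that $\hat\hbar$ cannot be replaced by $\hbar$ in Theorem \ref{thm:A}.

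\begin{mainthm}\label{thm:C}
Let $M$ be as in \textnormal{(E)} or \textnormal{(M)}, of dimension at least $6$, and let $\vartheta>0$. There is a Hamiltonian diffeomorphism $\phi$, supported in a ball, such that $\htop(\phi)\geq1$ and $\hbar(\phi;L,L')\leq\vartheta$ for all pairs $L,L'$.
\end{mainthm}

In particular, the invariants $\hbar$ and $\hat\hbar$ are different.

\begin{rem}
a. The earlier lower bounds for barcode entropy that we know of use a uniformly hyperbolic set. See \cite{CGG1} for the absolute entropy, which is defined through periodic orbits, \cite{Me} for the relative one, \cite{GGM} for geodesic flows, and the survey \cite{CGGM}. On surfaces, Katok's horseshoes \cite{Ka} then give equality with $\htop$. In dimension at least six, \c{C}ineli \cite{Ci} constructed maps with positive topological entropy and zero absolute barcode entropy, so periodic orbits cannot play the role of the chords in Theorem \ref{thm:A}. We do not know whether Theorem \ref{thm:C} holds in dimension four, or with $\vartheta=0$.

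b. For $M=D^*N$, the weighted categorical entropy defined with ambient approximating data is bounded above and below in \cite[\S5.1.6]{ABC} by relative barcode entropies at fixed accuracies. By Theorem \ref{thm:C} it can therefore be much smaller than $\htop$ at every accuracy. Theorem \ref{thm:A} suggests the correction. An iterated cone of $k$ fibers has at most $k$ bars when evaluated on a graph, and test families can be made of graphs. So the number of fibers needed to build $\phi^m(L)$ with accuracy $e^{-\delta m}$ has growth rate at least $\htop(\phi)$, for suitable $L$ and every $\delta>0$. We do not prove the matching upper bound for this cone-length.
\end{rem}

\subsection{Overview of the main ingredients and novelties}
The upper bounds use the Crofton inequality for Lagrangian tomographs from \cite{CGG1,CGG2}, with the dependence on $\epsilon$ made explicit.

The difficulty is the lower bound. A measure of maximal entropy can have zero Lyapunov exponents, and then there need be no horseshoe and no closing lemma. We do not close orbits. Instead we move the two Lagrangians to the endpoints of many orbit segments at once. Along a typical segment of length $m$, the linearized boundary value problem has an inverse of size $e^{o(m)}$, whatever the exponents are. This gives a version of the crossing energy estimate of \cite{GG,CGG1} with an energy gap $e^{-o(m)}$ in place of a constant. The Lagrangians only need to be placed with precision $e^{-o(m)}$, and that costs a subexponential factor in the number of segments.

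Theorem \ref{thm:B} uses an idea behind the approximability of Lagrangians by fibers \cite{ABC,GVZ}. There are functions of small variation whose gradient is large away from finitely many points \cite[\S3.3]{ABC}, and their graphs cross the disk bundle almost vertically. We need a version in which the number of points is polynomial in the inverse of the variation, and in which the points can be chosen at random.

In the example for Theorem \ref{thm:C}, the full entropy sits over a degenerate fixed point of a planar system, and a perturbation of Hofer size $O(m^{-2})$ removes most of its effect on $\phi^m$.

\subsection{Structure of the paper}
In \S\ref{sec:2} we recall what is needed about barcodes and prove the upper bounds. Section \ref{sec:3} contains the lower bound and completes the proof of Theorem \ref{thm:A}. Theorem \ref{thm:B} is proved in \S\ref{sec:4} and Theorem \ref{thm:C} in \S\ref{sec:5}.

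\section{Floer barcodes and volume}\label{sec:2}

This section fixes conventions and bounds barcodes from above. We fix a Riemannian metric on $M$. The letters $c,C$ denote positive constants that may change from line to line and never depend on $m$. The Hofer distance $d_H$ is defined using the oscillation norm.

\subsection{Setting}\label{sec:setting}
Let $\Lambda_0$ be the ring of series $\sum a_kT^{\lambda_k}$ with $a_k\in\Z_2$ and $0\leq\lambda_k\to\infty$. For transverse $L,L'$, the Floer complex is the free $\Lambda_0$-module generated by all points of $L\cap L'$. Its differential counts rigid strips $u$ with weight $T^{\omega(u)}$, for a generic path $J_t$ of compatible almost complex structures. In case (E) these are of contact type near $\partial M$.

The complex is a direct sum of copies of $\Lambda_0$ with zero differential and of complexes $\Lambda_0\xrightarrow{T^\beta}\Lambda_0$. The \emph{bar lengths} $\beta_i$ are $\infty$ for the summands of the first kind and $\beta$ for those of the second kind. We list them in decreasing order, followed by zeros. The following facts are standard, see \cite{FOOO,UZ} and \cite[\S3]{CGG1}.
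\begin{itemize}
\item[(F1)] The $\beta_i$ do not depend on $J_t$, and they do not change when a symplectomorphism as in (E) or (M) is applied to both Lagrangians. At most $\#(L\cap L')$ of them are non-zero.
\item[(F2)] If $L$ or $L'$ is replaced by a Hamiltonian isotopic Lagrangian at Hofer distance $d$, then each $\beta_i$ changes by at most $2d$.
\end{itemize}
By (F2) the $\beta_i$ extend continuously to non-transverse pairs. The next lemma is essentially contained in \cite[\S3]{CGG1}.

\begin{lem}\label{lem:isolated}
Suppose that $k$ points of $L\cap L'$ have the property that every non-constant strip with an end at one of them has area at least $\epsilon$. Then at least $k/2$ bars have length $\geq\epsilon$.
\end{lem}

\begin{proof}
Let $H$ be the homology of the complex reduced modulo $T^\epsilon$. The $k$ points span a direct summand with zero differential, so $H$ has $(\Lambda_0/T^\epsilon)^k$ as a summand. On the other hand, a bar of length $\geq\epsilon$ contributes at most two copies of $\Lambda_0/T^\epsilon$ to $H$. The contributions of all other bars are killed by some $T^{\epsilon'}$ with $\epsilon'<\epsilon$. Now compare the minimal number of generators of $T^{\epsilon'}H$ in the two descriptions.
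\end{proof}

Test families exist for the following reason. Given an interior point $z$, move $L_0$ by a Hamiltonian isotopy so that it passes through $z$. Then apply the flows of small polynomials of degree at most two in a Darboux chart at $z$, cut off away from $z$. This family has a regular point over $z$, so it covers a neighbourhood of $z$. Finitely many such families cover a compact set.

We use Yomdin's theorem \cite{Yo,Gr} in the following form. If $\{\Sigma_s\}$ is a smooth compact family of compact submanifolds, possibly with boundary, then
\begin{equation}\label{eq:yomdin}
\limsup_{m\to\infty}\frac1m\log\sup_s\vol(\phi^m\Sigma_s)\leq\htop(\phi).
\end{equation}

\subsection{The upper bound}

\begin{lem}\label{lem:crofton}
For each $L'$ there is $C$ such that $b_\epsilon(L,L')\leq C\epsilon^{-n/2}\vol(L)$ for all $L$ and all $0<\epsilon\leq1$. One constant $C$ works for all members $L'$ of a test family.
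\end{lem}

\begin{proof}
Fix a Weinstein neighbourhood of $L'$ and an embedding $(f_1,\dots,f_d):L'\to\R^d$. For $\xi\in\Xi=[-c,c]^{2d}$ put
$$k_\xi=\epsilon\sum_{i=1}^d\Big(\xi_i\cos\frac{f_i}{\sqrt\epsilon}+\xi_{d+i}\sin\frac{f_i}{\sqrt\epsilon}\Big),$$
and let $L'_\xi$ be the graph of $dk_\xi$. If $c$ is small, this graph lies in the neighbourhood and $d_H(L',L'_\xi)\leq\epsilon/2$. By (F1) and (F2), $b_\epsilon(L,L')\leq\#(L\cap L'_\xi)$ whenever this intersection is transverse.

In cotangent coordinates, $L\cap L'_\xi$ is the zero set of $\Psi(\xi,(x,p))=p-dk_\xi(x)$ on $L$. The second derivatives of $k_\xi$ are bounded independently of $\epsilon$, so the Jacobian of $\Psi$ along $L$ is at most $C$. For each $x$, the linear map $\xi\mapsto dk_\xi(x)$ is onto, with singular values at least $c\sqrt\epsilon$. Hence almost every $L'_\xi$ is transverse to $L$, and the coarea formula gives
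$$\int_\Xi\#(L\cap L'_\xi)\,d\xi\leq C\epsilon^{-n/2}\vol(L).$$
The last claim follows from $b_\epsilon(L,g_sL_0)=b_\epsilon(g_s^{-1}L,L_0)$.
\end{proof}

Since $\Pi_q=q\int_0^1\epsilon^{q-1}b_\epsilon\,d\epsilon$, the lemma gives $\Pi_q(L,L')\leq C\vol(L)$ for $q>n/2$. Together with \eqref{eq:yomdin} this shows:

\begin{cor}\label{cor:upper}
All the growth rates in Theorem \ref{thm:A} are at most $\htop(\phi)$, for every pair $L,L'$ and with $\limsup$ in place of $\lim$.
\end{cor}

\section{Isolated chords along typical orbits}\label{sec:3}

The aim here is to prove Proposition \ref{prop:main} and to deduce Theorem \ref{thm:A} from it. We fix two test families and an ergodic $\phi$-invariant probability measure $\mu$ with entropy $h_\mu>0$. Its support lies in the support of $\phi$.

\subsection{The main statement, and the idea of the proof}

\begin{prop}\label{prop:main}
Let $a_0,a_0'$ be regular points of the two families, and let $O,O'$ be neighbourhoods of them consisting of regular points. There are neighbourhoods $U$ of $e(a_0)$ and $U'$ of $e(a_0')$ with the following property. For all $\delta,c_0>0$ and all sufficiently large $m$ with $\mu(U\cap\phi^{-m}U')\geq c_0$, there are $a=(s,x)\in O$ and $a'=(s',x')\in O'$ such that $e(a),e(a')\in\supp\mu$ and
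\begin{equation}\label{eq:main}
b_{e^{-\delta m}}(\phi^mL_s,L'_{s'})>e^{(h_\mu-\delta)m}.
\end{equation}
\end{prop}

In \S\ref{sec:linear} we control the linearized dynamics along typical orbit segments. In \S\ref{sec:gap} we show that such a segment gives an isolated Floer generator, provided that the Lagrangians pass close to its endpoints in good directions. In \S\ref{sec:count} the pigeonhole principle provides one pair of Lagrangians that serves many segments.

\subsection{Linear estimates}\label{sec:linear}
For an orbit segment $z_j=\phi^j(z)$, $0\leq j\leq m$, consider sequences $v=(v_0,\dots,v_m)$ with $v_j\in T_{z_j}M$. The \emph{defect} of $v$ is the sequence $w_j=D\phi(v_j)-v_{j+1}$, $0\leq j<m$. All sequences carry the maximum norm. The segment is called \emph{$G$-stable} if:
\begin{itemize}
\item[(S1)] every $w$ is the defect of some $v$ with $|v|\leq G|w|$;
\item[(S2)] every $v$ with zero defect satisfies $|v|\leq G(|v_0|+|v_m|)$.
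\end{itemize}

\begin{lem}\label{lem:stable}
For $\delta>0$ and $\mu$-almost every $z$, the segment of length $m$ starting at $z$ is $e^{\delta m}$-stable for all large $m$.
\end{lem}

\begin{proof}
Let $E^+$ be the sum of the Oseledets spaces with positive exponent, $E^-$ the sum of all the others, and $\pr^\pm$ the projections. The Oseledets--Pesin reduction theorem \cite[Theorem S.2.10]{KM} provides a measurable Riemannian metric for which $E^+\perp E^-$ and both $D\phi|_{E^-}$ and $D\phi^{-1}|_{E^+}$ have norm at most $e^{\delta/4}$. Its ratio to the fixed metric varies subexponentially along almost every orbit. So for large $m$ and $0\leq i\leq j\leq m$,
$$\|D\phi^{j-i}\circ\pr^-_{z_i}\|\leq e^{\delta m/2},\qquad \|D\phi^{i-j}\circ\pr^+_{z_j}\|\leq e^{\delta m/2}.$$
For (S1) take
$$v_j=-\sum_{i<j}D\phi^{j-i-1}\pr^-w_i+\sum_{i\geq j}D\phi^{j-i-1}\pr^+w_i .$$
For (S2) write $v_j=D\phi^j\pr^-v_0+D\phi^{j-m}\pr^+v_m$.
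\end{proof}

Let $\Gamma$ be a Lagrangian subspace of $(\R^{2n}\oplus\R^{2n},-\omega_0\oplus\omega_0)$, and let $P,P'$ be Lagrangian subspaces of $\R^{2n}$. We say that $\Gamma$ is \emph{$C_0$-transverse} to $(P,P')$ if
$$|v|+|v'|\leq C_0\big(\mathrm{dist}(v,P)+\mathrm{dist}(v',P')\big)\quad\text{for all }(v,v')\in\Gamma .$$

\begin{lem}\label{lem:planes}
Let $V,V'$ be non-empty open sets of Lagrangian subspaces of $\R^{2n}$. There are $C_0$ and a finite subset of $V\times V'$ such that every $\Gamma$ is $C_0$-transverse to one of its elements.
\end{lem}

\begin{proof}
Given $\Gamma$, the space $\{v:(v,0)\in\Gamma\}$ is isotropic, so some $P\in V$ meets it trivially. The space $\{v':(v,v')\in\Gamma\text{ for some }v\in P\}$ is also isotropic, so some $P'\in V'$ meets it trivially. Then $\Gamma\cap(P\oplus P')=0$. This pair works, with a uniform constant, for all subspaces near $\Gamma$. The set of all $\Gamma$ is compact, and the claim follows.
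\end{proof}

\subsection{The energy gap}\label{sec:gap}
Fix a smooth family $J_t$, $t\in\R$, of compatible almost complex structures with $J_{t+1}=\phi^*J_t$. By (F1), the barcode of $(\phi^mL,L')$ can be computed from the strips $u:\R\times[0,m]\to M$ satisfying
$$\partial_\tau u+J_t\partial_tu=0,\qquad u(\tau,0)\in L,\qquad u(\tau,m)\in\phi^{-m}L',$$
after an arbitrarily small perturbation of $J_t$. Put $u_j(\tau,t)=\phi^j(u(\tau,t+j))$. All the $u_j$ solve the same equation, and their areas over $\R\times[0,1]$ add up to the area $E$ of $u$.

The mean value inequality \cite[Appendix C]{RS} states that a solution of small area $E$ on a disk of fixed radius satisfies $|du|^2\leq CE$ on a smaller disk. The same holds on a half-disk with boundary on a closed Lagrangian. So there are $E_0$ and $C$, independent of $m$, such that
\begin{equation}\label{eq:mvi}
E\leq E_0\quad\Longrightarrow\quad|du_j|\leq C\sqrt E\ \text{ on }\R\times[0,1],\quad 0\leq j<m .
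\end{equation}
These constants, and those below, are uniform for $L,L'$ in the test families. They are unaffected by $C^\infty$-small perturbations of $L$, $L'$ and $J_t$.

Let $U,U'$ be relatively compact subsets of Darboux charts. We use the charts to identify tangent spaces with $\R^{2n}$.

\begin{lem}\label{lem:gap}
Given $C_0$, there is $c>0$ such that the following holds for all $m$ and all $G\geq1$. Let $z_0,\dots,z_m$ be a $G$-stable segment in $\supp\mu$ with $z_0\in U$ and $z_m\in U'$. Let $\bar z\in L$ and $\bar z'\in L'$ be within distance $cG^{-4}$ of $z_0$ and $z_m$ respectively. Assume that the graph of $D\phi^m_{z_0}$ is $C_0$-transverse to $(T_{\bar z}L,T_{\bar z'}L')$. Then there is a point $y\in L\cap\phi^{-m}L'$ such that:
\begin{itemize}
\item[i.] $d(\phi^jy,z_j)\leq G^{-2}$ for $0\leq j\leq m$;
\item[ii.] if $L\pitchfork\phi^{-m}L'$, every non-constant strip with an end at $y$ has area at least $cG^{-8}$.
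\end{itemize}
\end{lem}

\begin{proof}
In a ball of fixed radius around $\bar z$, write $L$ as the zero set of a map $f$ to $\R^n$ with bounded $C^2$ norm and with $|Df_{\bar z}(v)|=\mathrm{dist}(v,T_{\bar z}L)$. Choose $f'$ for $L'$ in the same way. For a short sequence $v$ put $y_j=\exp_{z_j}v_j$ and
$$\F(v)=\Big(f(y_0),\ \big(\exp_{z_{j+1}}^{-1}(\phi y_j)-v_{j+1}\big)_{0\leq j<m},\ f'(y_m)\Big).$$
The source and the target of $\F$ have the same dimension, and its zeros are orbit segments from $L$ to $L'$. Each component depends on at most two of the $v_j$. Hence, in the maximum norms, the second derivative of $\F$ is bounded independently of $m$.

We first estimate $\mathcal D=D\F(0)$. The middle part of $\mathcal Dv$ is the defect of $v$. By (S1) we can write $v=v^*+v^\circ$, where $|v^*|\leq G|\mathcal Dv|$ and $v^\circ$ has zero defect. The pair $(v^\circ_0,v^\circ_m)$ lies in the graph of $D\phi^m_{z_0}$. Transversality therefore gives, if $c$ is small,
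$$|v^\circ_0|+|v^\circ_m|\leq C\big(|Df_{z_0}v^\circ_0|+|Df'_{z_m}v^\circ_m|\big)\leq CG|\mathcal Dv| .$$
By (S2) we get $|v|\leq CG^2|\mathcal Dv|$. So $\mathcal D$ is invertible and $\|\mathcal D^{-1}\|\leq CG^2$.

Let $B$ be the closed ball $|v|\leq\varrho=c_1G^{-2}$. Choose $c_1\leq 1$ so small that $v\mapsto v-\mathcal D^{-1}\F(v)$ is $\frac12$-Lipschitz on $B$. Then $|\F(v)-\F(\tilde v)|\geq c_2G^{-2}|v-\tilde v|$ on $B$. We have $|\F(0)|\leq CcG^{-4}$. If $c$ is small compared with $c_1$, the contraction principle shows that $\F$ has exactly one zero in $B$, and that this zero has norm at most $\varrho/2$. It defines the point $y$ and proves i. Moreover,
\begin{equation}\label{eq:barrier}
|\F|\geq c_3G^{-4}\quad\text{on }\partial B .
\end{equation}

Now let $u$ be a strip with an end at $y$ and with area $E<cG^{-8}$. Put $y_j(\tau)=\phi^j(u(\tau,j))$. Then $y_0(\tau)\in L$ and $y_m(\tau)\in L'$. Also $y_j(\tau)=u_j(\tau,0)$ and $y_{j+1}(\tau)=\phi(u_j(\tau,1))$. By \eqref{eq:mvi},
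$$d\big(\phi y_j(\tau),y_{j+1}(\tau)\big)\leq C\sqrt E\qquad\text{for all }j,\tau .$$
As long as the sequence $(y_j(\tau))$ corresponds to a point $v(\tau)\in B$, we thus have $|\F(v(\tau))|\leq C\sqrt c\,G^{-4}$. For small $c$, \eqref{eq:barrier} shows that $v(\tau)$ never reaches $\partial B$. It lies in the interior of $B$ near one end, hence for all $\tau$. The other end of $u$ is then a zero of $\F$ in $B$, so it is $y$ as well.

Each $y_j(\cdot)$ is therefore a small loop near $z_j$. Let $\alpha_j$ be the symplectic area of a small disk that it bounds. We have $\alpha_0=\alpha_m=0$, because these two loops lie in $L$ and $L'$. By \eqref{eq:mvi}, $u_j$ maps $\R\times[0,1]$ into a small ball around $z_j$. Since $\phi$ is symplectic, its area is $\alpha_j-\alpha_{j+1}$. The sum over $j$ telescopes, so $E=0$ and $u$ is constant.
\end{proof}

\subsection{Proof of Proposition \ref{prop:main}}\label{sec:count}
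Since $a_0$ is regular, there are a small cube $U$ around $e(a_0)$ in a Darboux chart and a non-empty open set $V$ of Lagrangian subspaces with the following property. For all $z\in U$ and $P\in V$ there is $a=(s,x)\in O$ with $e(a)=z$ and $T_zL_s=P$. Choose $U',V'$ in the same way, and apply Lemma \ref{lem:planes} to $V,V'$.

Fix $\delta,c_0>0$, and put $G=e^{\delta m}$ and $r=e^{-5\delta m}$. Let $B_m(z,\varrho_0)$ be the set of points whose first $m$ iterates stay $\varrho_0$-close to those of $z$. The Brin--Katok theorem \cite{BK} states that, for $\mu$-almost every $z$,
$$\lim_{\varrho_0\to0}\ \liminf_{m\to\infty}\ -\frac1m\log\mu(B_m(z,\varrho_0))=h_\mu .$$
We combine it with Lemma \ref{lem:stable}. There is $\varrho_0>0$ such that, for all large $m$, the points $z\in\supp\mu$ outside a set of measure $c_0/2$ satisfy
\begin{equation}\label{eq:good}
\mu(B_m(z,\varrho_0))\leq e^{-(h_\mu-\delta)m},\qquad\text{and }z,\dots,\phi^mz\text{ is }G\text{-stable}.
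\end{equation}

Suppose that $\mu(U\cap\phi^{-m}U')\geq c_0$. Divide $U$ and $U'$ into $O(r^{-2n})$ pieces of diameter at most $r$. To each $z\in U\cap\phi^{-m}U'$ that satisfies \eqref{eq:good} we attach three labels:
\begin{itemize}
\item[-] the piece containing $z$;
\item[-] the piece containing $\phi^mz$;
\item[-] a pair $(P,P')$ from the finite set of Lemma \ref{lem:planes} to which the graph of $D\phi^m_z$ is $C_0$-transverse.
\end{itemize}
There is a set $A$ with $\mu(A)\geq cr^{4n}$ on which all three labels are constant. Pick $z_*\in A$. Choose $a\in O$ and $a'\in O'$ so that $L=L_s$ passes through $z_*=e(a)$ with tangent space $P$, and $L'=L'_{s'}$ passes through $\phi^mz_*=e(a')$ with tangent space $P'$.

Let $A_0\subset A$ be a maximal $(m,\varrho_0)$-separated subset. The sets $B_m(z,\varrho_0)$ with $z\in A_0$ cover $A$, so \eqref{eq:good} gives
$$\#A_0\geq c\,e^{(h_\mu-\delta-20n\delta)m}.$$
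For large $m$ we have $r\ll G^{-4}$, so Lemma \ref{lem:gap} applies to every $z\in A_0$ with the same $L,L'$. With $C_0$ doubled, it also applies to all sufficiently small perturbations of $L'$, among which we choose transverse ones. The resulting intersection points are distinct because $2G^{-2}<\varrho_0$. By Lemma \ref{lem:isolated}, each perturbed pair has at least $\#A_0/2$ bars of length at least $ce^{-8\delta m}$. By (F2) the same is true for $(\phi^mL,L')$. Replacing $\delta$ by $\delta/(20n+10)$ we obtain \eqref{eq:main}. \qed

\subsection{Proposition \ref{prop:main} implies Theorem \ref{thm:A}}
By Corollary \ref{cor:upper} we may assume that $h=\htop(\phi)>0$, and we only need lower bounds. Since $\phi$ is $C^\infty$, it has an ergodic measure $\mu$ with $h_\mu=h$ \cite{Ne}.

The families cover $\supp\mu$. So finitely many sets $U\times U'$ given by the proposition cover $\supp\mu\times\supp\mu$. For each $m$, one of them satisfies $\mu(U\cap\phi^{-m}U')\geq c_0$, where $1/c_0$ is their number. We record the conclusion.

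\begin{cor}\label{cor:allm}
If $h=\htop(\phi)>0$, then for every $\delta>0$ and all large $m$ there are $s,s'$ with $b_{e^{-\delta m}}(\phi^mL_s,L'_{s'})>e^{(h-\delta)m}$.
\end{cor}

We have $d_H(\phi^mL_s,\phi^mL_{\tilde s})=d_H(L_s,L_{\tilde s})\leq C|s-\tilde s|$ for nearby parameters. By (F2), the bars in the corollary keep at least half of the length $e^{-\delta m}$ when $s$ and $s'$ move by $ce^{-\delta m}$. So the integral in point i.\ is at least $c\,e^{(h-K\delta)m}$, where $K=1+q+\dim S+\dim S'$. As $\delta$ is arbitrary, point i.\ follows.

For point ii., let $Z$ be the set of pairs $(a,a')$ of regular points with $e(a),e(a')\in\supp\mu$. It is non-empty and locally compact. Let $Z_k\subset Z$ be the subset on which \eqref{eq:main} holds with $\delta=1/k$ for some $m\geq k$. The set $Z_k$ is open because the $\beta_i$ are continuous.

It is also dense. Indeed, for $(a_0,a_0')\in Z$ the sets $U,U'$ of the proposition have positive measure. By ergodicity, $\mu(U\cap\phi^{-m}U')\geq\frac12\mu(U)\mu(U')$ for infinitely many $m$, so the proposition gives a point of $Z_k$ in $O\times O'$.

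By Baire's theorem there is a point in all the $Z_k$. For the corresponding $L,L'$ we have $m_k\to\infty$ with
$$b_{e^{-m_k/k}}(\phi^{m_k}L,L')>e^{(h-1/k)m_k}.$$
Pass to a subsequence along which $m_k$ increases. Put $\epsilon_{m_k}=e^{-m_k/k}$, and $\epsilon_m=1$ for all other $m$. This shows that $\hat\hbar(\phi;L,L')\geq h$. The bound for $\Pi_q$ follows from $\Pi_q\geq\epsilon^qb_\epsilon$. \qed

\section{Approximation by fibers and Ma\~n\'e's formula}\label{sec:4}

In this section we prove Theorem \ref{thm:B}. We write $D_R=\{|p|\leq R\}\subset T^*N$. All Floer complexes are taken in a disk bundle large enough to contain the Lagrangians involved. By a \emph{graph} we mean the graph of an exact $1$-form.

\subsection{Sawtooth Lagrangians}

\begin{lem}\label{lem:saw}
For each $R\geq1$ there are a test family of graphs $\{L_s\}$ covering $D_1$ and a constant $C\geq 1$ with the following property. Let $s\in S$ and $0<\sigma<1/C$. Let $w\geq0$ be an integrable function on $N$, and let $Z\subset N$ be a null set. Then there are a finite set $X\subset N\setminus Z$ and graphs $L^\kappa\subset D_C$, defined for small $\kappa>0$, such that:
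\begin{itemize}
\item[i.] $\#X\leq C\sigma^{-n}$ and $\sum_{x\in X}w(x)\leq C\sigma^{-n}\int_Nw$;
\item[ii.] $d_H(L_s,L^\kappa)\leq C\sigma$;
\item[iii.] inside $D_R$, the graph $L^\kappa$ converges in $C^1$ to $\bigcup_{x\in X}F_x$ as $\kappa\to0$.
\end{itemize}
\end{lem}

\begin{proof}
We first construct the family. Choose a finite-dimensional space of functions on $N$ that surjects onto the $2$-jets at every point. Let $S_0$ be a closed ball in it, so large that every covector in $D_1$ is a value of $df$ for some $f\in\mathrm{Int}(S_0)$. Put $R_1=R+1+\max_{f\in S_0}\|df\|_{C^0}$.

Given $x_0\in N$, choose a Morse function $\Phi$ with a critical point at $x_0$. Around its critical points take disjoint charts $Q=[-4r,4r]^n$ in which $\Phi=\mathrm{const}+\sum\pm x_i^2$. Choose $R_2$ so that, in these charts, a covector with a coordinate of absolute value $\geq R_2$ has norm larger than $R_1$. Then choose $A$ with $2Ar\geq R_2$ and such that $|A\,d\Phi|>R_1$ outside the charts.

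The graphs of $d(A\Phi+f)$, $f\in S_0$, form a test family all of whose interior points are regular. It covers $D_1\cap F_{x_0}$, and hence the part of $D_1$ over a neighbourhood of $x_0$. Finitely many such families make up $\{L_s\}$.

Now fix $L_s$, given by $\Phi$, $A$ and $f$. Let $k_0=\lceil r/\sigma\rceil+1$, and pick nodes $t_k\in[k\sigma,(k+\frac12)\sigma]$ for $|k|\leq k_0$. For small $\sigma$ the two extreme nodes satisfy $r\leq|t|<2r$. Let $W$ be the piecewise linear function with these nodes that vanishes at and beyond the extreme ones and has $W(t_k)=(-1)^kA'\sigma$ at the others. Here $\frac23A'=4Ar+R_2$.

Between the extreme nodes the slopes of $W$ have absolute value in $[\frac23A',4A']$. It follows that the derivative of $\pm At^2+W(t)$ has absolute value at least $R_2$ away from the nodes. Smooth $W$ to a function $W^\kappa$ by replacing each jump of $W'$ with a fixed strictly monotone profile, rescaled to width $\kappa$.

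Make such a choice $W_i$ for each coordinate of each chart. Let $\chi$ be a cut-off function supported in $\mathrm{Int}(Q)$ and equal to $1$ on $[-2r,2r]^n$. Put
$$\Phi^\kappa=A\Phi+\sum_Q\chi\cdot\sum_iW_i^\kappa(x_i),$$
and let $L^\kappa$ be the graph of $d(\Phi^\kappa+f)$. We have $|\Phi^\kappa-A\Phi|\leq C\sigma$ and $|d\Phi^\kappa|\leq C$. This gives ii.\ and $L^\kappa\subset D_C$.

At a point of $Q\setminus[-2r,2r]^n$, some $|x_j|$ exceeds $2r$. There $\partial_j\Phi^\kappa=\pm2Ax_j+O(\sigma)$, which has absolute value at least $R_2$. So the graph of $d\Phi^\kappa$ meets $D_{R_1}$ only over the cubes $[-2r,2r]^n$. Over such a cube it is a product of $n$ curves. In the strip $|p_i|<R_2$, each curve converges smoothly to vertical segments crossing the strip, placed at those nodes where the derivative changes sign. Hence, inside $D_{R_1}$, the graph converges to the fibers over a subset $X$ of the grid of nodes. Translation by $df$ preserves fibers, so iii.\ holds.

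Finally, choose all nodes independently and uniformly in their intervals. Each grid point is then uniformly distributed in its own cube of side $\sigma/2$, and these cubes are disjoint. The grid avoids $Z$ almost surely, and the expected sum of $w$ over it is at most $C\sigma^{-n}\int_Nw$. So some choice satisfies i.
\end{proof}

\subsection{Proof of Theorem \ref{thm:B} i}
After rescaling the metric, we may assume that $\phi$ is supported in the interior of $D_1$. Put
$$\nu(x,y)=\#(\phi^mF_x\cap F_y),\qquad I_m=\int_{N\times N}\nu .$$
For $x\neq y$, all these intersection points lie in the support of $\phi$. The area formula gives $\int_N\nu(x,y)\,dy\leq C\vol(\phi^m(F_x\cap D_1))$. By \eqref{eq:yomdin}, $\limsup\frac1m\log^+I_m\leq h=\htop(\phi)$. So we may assume that $h>0$.

Apply Lemma \ref{lem:saw} with $R=1$, and call the resulting constant $C_1$. Apply it again with $R=C_1+1$ to get a second test family. Fix $\delta>0$ and put $\epsilon=e^{-\delta m}$. For large $m$, Corollary \ref{cor:allm} gives members $L,L'$ of the two families with
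$$b_\epsilon(\phi^mL,L')>e^{(h-\delta)m}.$$
Take $\sigma=c\epsilon$, with $c$ so small that the two Hofer distances in Lemma \ref{lem:saw} ii.\ are at most $\epsilon/4$.

By Sard's theorem, for almost all $(x,y)$ we have $x\neq y$ and $\phi^mF_x\pitchfork F_y$. Call such pairs \emph{good}. Apply the lemma to $L'$ with $w(y)=\int_N\nu(x,y)\,dx$, excluding the null set of those $y$ for which $(x,y)$ is not good for almost every $x$. This gives a set $Y$ and graphs $L'^{\kappa'}$. Then apply the lemma to $L$ with $w(x)=\sum_{y\in Y}\nu(x,y)$. This gives a set $X$ and graphs $L^\kappa$, and we can arrange that all pairs in $X\times Y$ are good. We have
$$\sum_{X\times Y}\nu(x,y)\leq C\sigma^{-2n}I_m .$$

Let $y\in Y$. For small $\kappa$, the Lagrangian $\phi^mL^\kappa$ meets $F_y\cap D_1$ transversely, in $\sum_{x\in X}\nu(x,y)$ points. Outside $D_1$ it coincides with the graph $L^\kappa$, so it meets $F_y$ there in at most one more point, again transversely.

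Fix such a $\kappa$. Since $\phi^mL^\kappa\sub\!\!\!\!\!\phantom{x}$ lies in $D_{C_1}$, for small $\kappa'$ it is transverse to $L'^{\kappa'}$, and
$$\#\big(\phi^mL^\kappa\cap L'^{\kappa'}\big)\leq\sum_{X\times Y}\nu(x,y)+\#Y .$$
By (F1) and (F2), the left hand side is at least $b_\epsilon(\phi^mL,L')$. Therefore
$$e^{(h-\delta)m}\leq Ce^{2n\delta m}(I_m+1)$$
for all large $m$. As $\delta$ is arbitrary, $\liminf\frac1m\log^+I_m\geq h$. \qed

\subsection{Proof of Theorem \ref{thm:B} ii}
Realize the contact form on a fiberwise star-shaped hypersurface $\{r=1\}\subset T^*N$, with $r$ positively homogeneous of degree one. Let $\phi$ be the time-one map of $k(r)$, where $k$ is constant on $[0,1]$ and zero on $[2,\infty)$. We require that $k'$ increase strictly from $0$ to $1$ on $[1,\frac32]$ and decrease strictly back to $0$ on $[\frac32,2]$.

On the level $r$, the map $\phi$ is conjugate to $\rho^{k'(r)}$ by fiberwise rescaling. Every ergodic measure lives on one level, so $\htop(\phi)=\htop(\rho^1)$ by the variational principle. For $x\neq y$, the points of $\phi^mF_x\cap F_y$ correspond to pairs consisting of a level $r$ and a Reeb chord of length $mk'(r)>0$. Hence
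$$n_m(x,y)\leq\#(\phi^mF_x\cap F_y)\leq2n_m(x,y).$$
The claim follows from point i.\ and the monotonicity of $n_T$ in $T$. \qed

\section{Barcode entropy at fixed accuracy}\label{sec:5}

This last section proves Theorem \ref{thm:C}, which we deduce from the following statement.

\begin{prop}\label{prop:example}
Let $n\geq3$ and $\vartheta>0$. There are Hamiltonian diffeomorphisms $\phi$ and $\psi_m$ of $\R^{2n}$, generated by Hamiltonians supported in a fixed ball, such that $\htop(\phi)\geq1$, $d_H(\phi^m,\psi_m)\leq Cm^{-2}$, and $\|D\psi_m\|_{C^0}\leq e^{\vartheta m}$ for large $m$.
\end{prop}

Indeed, apply the proposition with $\vartheta/(2n)$ and rescale the ball into a Darboux chart of $M$. For fixed $\epsilon$ and large $m$, (F2) and Lemma \ref{lem:crofton} give
$$b_\epsilon(\phi^mL,L')\leq b_{\epsilon/2}(\psi_mL,L')\leq C\epsilon^{-n/2}\vol(\psi_mL)\leq e^{\vartheta m}.$$
So $\hbar(\phi;L,L')\leq\vartheta$.

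\subsection{The choice of $\phi$ and $\psi_m$}
Fix a smooth function $K$ on $\R^{2n-2}$, equal to $1$ outside a ball, whose flow $\phi_K^t$ has entropy at least $1$ on a compact invariant subset of $K^{-1}(0)$. To obtain it, take a compactly supported Hamiltonian diffeomorphism of $\R^{2n-4}$ with entropy at least $1$. Realize its suspension as the zero level of an autonomous Hamiltonian, embed a neighbourhood of the relevant compact set in $\R^{2n-2}$, and extend. We have $\|D\phi_K^t\|\leq e^{\lambda|t|}$ for some $\lambda$.

Consider the annulus $(\R/8\Z)\times\R$ with coordinates $y=(\theta,p)$. Choose a function $\alpha(\theta)$ equal to $\theta^2$ on $[-1,1]$ and to $0$ on $[3,5]$. Choose $\chi(\theta)\in[0,1]$ supported in $[-1,1]$ and equal to $1$ on $[-\frac12,\frac12]$. For $\eta\geq0$ put
$$F_\eta(\kappa,y)=p^3+(\kappa^2+\eta)p+\alpha(\theta)+\kappa\chi(\theta).$$

Let $\varrho>0$ be small. Choose $g:\R\to[0,1]$ supported in $[-\varrho,\varrho]$, equal to $1$ near $0$, with $|g'|\leq2/\varrho$. Choose $f$ supported in $[-\varrho^2,\varrho^2]$, equal to the identity near $0$, with $|f'|\leq1$. Define
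$$H_\eta(x,y)=g(K(x))\,f\big(F_\eta(K(x),y)\big).$$
For small $\eta$ these functions are supported in a fixed compact subset of the product of $\R^{2n-2}$ and the annulus, which we embed in $\R^{2n}$.

Let $\phi$ be the time-one map of $H_0$. Let $\psi_m$ be the time-$m$ map of $H_\eta$ with $\eta=m^{-3}$. Since $|H_\eta-H_0|\leq C\eta$, we have $d_H(\phi^m,\psi_m)\leq Cm^{-2}$.

The flow of $H_\eta$ preserves $\kappa=K(x)$ and $E=F_\eta(\kappa,y)$. The point $y(t)$ follows the flow of $F_\eta(\kappa,\cdot)$ at the constant speed $g(\kappa)f'(E)\in[-1,1]$. The other component is $x(t)=\phi_K^{\tau(t)}(x)$, where
\begin{equation}\label{eq:tau}
\dot\tau=g'(\kappa)f(E)+g(\kappa)f'(E)\big(\chi(\theta)+2\kappa p\big).
\end{equation}
For $\eta=\kappa=0$ the point $y=(0,0)$ is fixed, and there $\dot\tau=1$. Hence $\htop(\phi)\geq1$.

\subsection{Proof of Proposition \ref{prop:example}}
It remains to estimate $D\psi_m$. Let $0<\eta\leq\varrho^2$, and consider an orbit with $|\kappa|\leq\varrho$ and $|E|\leq\varrho^2$. In this subsection $C$ is also independent of $\varrho$.

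Put $a=\kappa^2+\eta$ and $w=p^3+ap=E-\alpha(\theta)-\kappa\chi(\theta)$. Along the flow of $F_\eta(\kappa,\cdot)$ we have $\dot\theta=3p^2+a$, and so
$$\max(|w|^{2/3},a)\leq\dot\theta\leq3|w|^{2/3}+a .$$
On $[3,5]$ we have $w=E$. The time needed to cross this interval therefore satisfies
$$T_{\mathrm{slow}}\geq\frac{2}{3|E|^{2/3}+a}.$$
Put $b=E-\kappa$. For $|\theta|\leq\frac12$ we have $w=b-\theta^2$, and for $\frac12\leq|\theta|\leq1$ we have $|w|\geq\frac18$. So the time needed to cross $[-1,1]$ satisfies
$$T_{\mathrm{box}}\leq C+\int_\R\frac{d\theta}{\max(|b-\theta^2|^{2/3},a)}\leq C\min\big(|b|^{-1/6},a^{-1/4}\big).$$
The two bounds on the integral come from rescaling $\theta$ by $|b|^{1/2}$ and by $a^{3/4}$.

In particular $T_{\mathrm{box}}\leq C\eta^{-1/4}=Cm^{3/4}$. Using $|E|\leq|b|+\sqrt a$, we also get
$$T_{\mathrm{box}}/T_{\mathrm{slow}}\leq C\big(|b|^{1/2}+a^{1/12}\big)\leq C\varrho^{1/6}.$$
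Between two crossings of $[-1,1]$ the orbit crosses $[3,5]$. So, in time at most $m$, it spends at most $T_{\mathrm{box}}(2+m/T_{\mathrm{slow}})$ over the support of $\chi$. The terms of \eqref{eq:tau} that do not involve $\chi$ are bounded by $C\varrho$. We conclude that
\begin{equation}\label{eq:taubound}
|\tau(m)|\leq C\varrho^{1/6}m+Cm^{3/4}.
\end{equation}

Since $\partial_pF_\eta\geq\eta$, we can use $(\kappa,E,\theta)$ as coordinates. In them, $p$ and $v=3p^2+a\geq\eta$ have first derivatives bounded by $C/\eta$. The flow of $H_\eta$ is determined by
$$\int_{\theta(0)}^{\theta(t)}\frac{d\theta}{v}=t\,g(\kappa)f'(E),$$
where $|\theta(t)-\theta(0)|\leq Ct$. Differentiate this identity, and then \eqref{eq:tau}. For fixed $\varrho$, we find that the derivatives of $y(m)$ and $\tau(m)$ with respect to the initial conditions are bounded by a polynomial in $m$ and $\eta^{-1}=m^3$.

Thus $\|D\psi_m\|$ is at most a polynomial in $m$ times $e^{\lambda|\tau(m)|}$. By \eqref{eq:taubound}, it is at most $e^{\vartheta m}$ for large $m$, as soon as $C\lambda\varrho^{1/6}<\vartheta$. \qed

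\end{document}
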